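\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qand}{\quad\textrm{and}\quad}
\newcommand{\asub}{\subset^{*}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}[section]

\begin{document}

\title{Cofinite subsets of additive bases with large orders}
\author{Claude}
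\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s and Graham asked how large the order of an asymptotic basis of order $h$ can become when one element is removed. We prove that the answer is exactly $\lfloor h(h+4)/3\rfloor$ for all large $h$. When $k$ elements are removed, we prove that the largest order is asymptotic to $h^{k+1}/((k+1)!\,\vartheta_{k+1})$, where $\vartheta_d$ is the lattice covering density of the $d$-dimensional simplex. The upper bounds hold uniformly in all infinite abelian groups. The proofs adapt the approach of Bj\"orklund, Fish and Shkredov to sets of transfer times.
\end{abstract}

\keywords{Additive bases, inverse theorems, transfer times, lattice coverings}
\subjclass[2020]{Primary: 11B13; Secondary: 11P70, 37A44, 52C17}
\maketitle

\section{Introduction}

The following conventions are in force in the whole paper.
\begin{itemize}
\item $G$ is an infinite discrete abelian group, written additively.
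\item Either $T=G$, or $G=\bZ$ and $T=\bN_0=\{0,1,2,\ldots\}$.
\item $jA$ is the set of sums of exactly $j$ elements of $A$, repetitions allowed, and $0A=\{0\}$.
\item $U\asub V$ means that $U\setminus V$ is finite.
\end{itemize}

The \emph{order} of a set $A\subset G$ is
\[
\ord(A)=\inf\{h\geq 1 \mid T\asub hA\},
\]
and a subset of $T$ of finite order is called a \emph{basis}. Since $T\asub T+g$ for all $g\in G$, the order is invariant under translations. We shall study the quantity
\begin{equation}\label{defX}
X_T(h,k)=\sup\big\{\ord(A\setminus F) \mid A\subset T,\ \ord(A)\leq h,\ |F|\leq k,\ \ord(A\setminus F)<\infty\big\}.
\end{equation}
The function $X(h)=X_{\bN_0}(h,1)$ goes back to Erd\H{o}s and Graham \cite{EG}. Their question about its growth is Problem 336 in \cite{Bloom}.

A periodic model shows what to expect. The set $B=\{0,1\}+q\bN_0$ has order $q-1$. Let us add $k$ integers $f_1,\ldots,f_k$ to it, and let $\Lambda$ be the kernel of the map
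\[
\bZ^{k+1}\to\bZ/q\bZ,\qquad (y,x_1,\ldots,x_k)\mapsto y+x_1f_1+\cdots+x_kf_k .
\]
If the enlarged set has order at most $h$, then $\Lambda+h\Delta_{k+1}$ contains $\bZ^{k+1}$, where
\[
\Delta_d=\{x\in[0,\infty)^d \mid x_1+\cdots+x_d\leq 1\}
\]
and $h\Delta_d$ is its dilate. So in this model, making $q$ large amounts to finding a thin lattice covering by simplices. We set
\begin{equation}\label{defkappa}
\vartheta_d=\inf\Big\{\frac{\vol(\Delta_d)}{\covol(\Lambda)} \ \Big|\ \Lambda \textrm{ is a lattice},\ \Lambda+\Delta_d=\bR^d\Big\}
\qand
\kappa_k=\frac{1}{(k+1)!\,\vartheta_{k+1}} .
\end{equation}
A general basis need not be periodic, and may well have density zero. This leads to three questions.
\begin{itemize}
\item Can a general basis do asymptotically better than the periodic model?
\item Can the maximum in \eqref{defX} be computed exactly?
\item What do the extremal bases look like?
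\end{itemize}
We answer the first question for every $k$, and the other two for $k=1$ and large $h$.

\begin{remark}[Earlier work]
Erd\H{o}s and Graham showed that $X(h)/h^2$ lies asymptotically between $1/4$ and $5/4$. Grekos \cite{Gr} raised the lower constant to $1/3$, and Nash \cite{Na} lowered the upper one to $1/2$. Plagne \cite{Pl} then proved that
\[
\Big\lfloor \frac{h(h+4)}{3}\Big\rfloor\leq X(h)\leq \frac{h(h+1)}{2}+\Big\lceil\frac{h-1}{3}\Big\rceil .
\]
For fixed $k$, Nash and Nathanson \cite{NN} showed that $X_{\bN_0}(h,k)$ has order of magnitude $h^{k+1}$. Better lower bounds were given by Jia \cite{Jia}, and the upper bound in \cite{Na} has leading coefficient $1/(k+1)!$. The problem was extended to groups by Lambert, L\^e and Plagne \cite{LLP}. For an arbitrary infinite abelian group, Bienvenu, Girard and L\^e \cite{BGL} used invariant means to prove that $X_G(h,k)=O_k(h^{2k+1})$.
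\end{remark}

\begin{remark}[What is new]
We recall an online announcement, from 2026, of a computer-generated proof that $X(h)\sim h^2/3$. We have not been able to examine it, and we claim no priority for that asymptotic formula. To our knowledge, the exact value of $X(h)$ for large $h$, the structure of the extremal bases, the asymptotic formula for $k\geq2$, and the sharp bounds in general groups are new.
\end{remark}

\subsection{Main results}

Our first theorem says that Plagne's lower bound is the truth. We write
\[
q_h=\Big\lfloor \frac{h(h+4)}{3}\Big\rfloor+1 .
\]

\begin{theorem}\label{thm1}
There is an absolute constant $h_o$ such that
\[
X(h)=\Big\lfloor \frac{h(h+4)}{3}\Big\rfloor,\quad\textrm{for all $h\geq h_o$}.
\]
More generally, for every $T$ and all $h\geq h_o$ we have $X_T(h,1)\leq q_h-1$, with equality if and only if $G$ has a cyclic quotient of order $q_h$.
\end{theorem}

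The constant $h_o$ is effective but large, and we do not determine $X(h)$ for small $h$. For completeness, we give a lattice version of the lower bound in \cite{Pl}.

\begin{example}[The bound is attained]\label{ex1}
Let $h\geq3$ and $H=h+2$. Choose the integer $a$ with $3a-H\in\{-1,1,3\}$. Then $t=(H+a-1)/2$ is an integer and $2\leq a<t$. The vectors $u=(t+1,-a)$ and $v=(-a,t)$ span a lattice $\Lambda\subset\bZ^2$ of index
\[
t(t+1)-a^2=\frac{H^2}{3}-\frac{(3a-H)^2}{12}-\frac14=q_h .
\]
The coordinates of $u-v$ add up to $1$, so $(-1,1)$ generates $\bZ^2/\Lambda$. We can thus identify this group with $\bZ/q_h\bZ$ in such a way that $(1,0)$ and $(0,1)$ become $g$ and $g+1$, for some $g$.

In a given coset of $\Lambda$, take a point $(x,y)\in\bN_0^2$ with $x+y$ minimal. Subtracting $u$, $v$ or $u+v$ must take us out of $\bN_0^2$. Hence $x\leq t$ and $y\leq t-1$, and either $x\leq t-a$ or $y\leq t-a-1$. It follows that $x+y\leq 2t-a-1=h$. The zero coset also contains the non-zero point $u+v\in\bN_0^2$, with coordinate sum $H-a\leq h$. So every residue is a sum of between $1$ and $h$ elements of $\{g,g+1\}$.

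If $\pi:G\to\bZ/q_h\bZ$ is a surjective homomorphism and $B=T\cap\pi^{-1}(\{g,g+1\})$, we conclude that
\[
\ord(B\cup\{0\})\leq h\qand \ord(B)=q_h-1 .
\]
\end{example}

The element removed here is $0$. Hence Theorem \ref{thm1} also settles, for large $h$, the formulation in \cite{EG}, which concerns the exact order of a set representing all large integers with \emph{at most} $h$ summands.

Our second theorem shows that two residue classes lie behind every extremal basis.

\begin{theorem}\label{thm2}
Let $h\geq h_o$, let $A$ be a basis of order at most $h$, and suppose that $\ord(A\setminus\{f\})=q_h-1$. Then there exist
\begin{enumerate}
\item[(i)] a homomorphism $\pi$ from $G$ onto $\bZ/q_h\bZ$,
\item[(ii)] an element $g\in\bZ/q_h\bZ$,
\end{enumerate}
such that $\pi(A\setminus\{f\})=\{g,g+1\}$.
\end{theorem}

\subsection{Removing several elements}

For every $k$, the periodic model gives the correct asymptotics.

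\begin{theorem}\label{thm3}
For every $k\geq1$ there is a constant $C_k$, independent of $T$, such that
\begin{equation}\label{upperk}
X_T(h,k)\leq \kappa_k(h+k+1)^{k+1}+C_kh,\quad\textrm{for all $h\geq C_k$}.
\end{equation}
If $G$ has unbounded exponent, in particular if $T=\bN_0$, then
\[
\lim_{h\to\infty}\frac{X_T(h,k)}{h^{k+1}}=\frac{1}{(k+1)!\,\vartheta_{k+1}} .
\]
If $G$ has bounded exponent, then the limit is zero.
\end{theorem}

\begin{remark}
A simplex of dimension $d\geq2$ does not tile by translations, so $\vartheta_d>1$. Thus \eqref{upperk} improves the leading coefficient of Nash for every $k$. F\'ary \cite{Fa} proved that $\vartheta_2=3/2$. As far as we know, $\vartheta_d$ has not been computed for any $d\geq3$. We refer to \cite{DF} for the bound $\vartheta_3\leq125/63$ and for the link between these constants and finite abelian Cayley digraphs.
\end{remark}

\subsection{An outline of the proofs}

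Bj\"orklund, Fish and Shkredov \cite{BFS}, building on \cite{BF}, analyse a small set of transfer times in three steps. They pass to a compact group, use Kneser's theorems to reduce to a circle or a finite quotient, and then show that the resulting containment is essentially an equality. We apply this scheme to the iterated sumsets of $B=A\setminus F$.

Although $B$ may be very sparse, $O_k(h^k)$ translates of $hB$ cover almost all of $T$. If a multiple of $hB$ misses infinitely many points of $T$, these points produce a set of transfer times which avoids a slightly smaller multiple. It follows that the order of $hB$ exceeds the order of its closure in the Bohr compactification by at most $3$ (Proposition \ref{corr}).

If $\ord(B)$ is comparable to $h^{k+1}$, then Kneser's theorem forces the multiples of this closure to grow linearly. From this we obtain a character which maps $B$ into an arc of length $w$, where
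\[
\ord(B)\leq \frac1w+O(h)
\]
(Proposition \ref{mainprop}). The number $1/w$ is the covolume of a lattice covering by simplices, and \eqref{upperk} follows.

The error $O(h)$ is too large for Theorem \ref{thm1}. However, when $k=1$ the covering is close to the optimal covering by triangles, and we can locate points near two sides of the triangle which are covered only once. Almost all elements of $T$ above such a point lie in one prescribed sumset $jB$. This reduces the error first to $O(1)$, and then gives the exact order. It takes the place of the overshoot relation in \cite{BFS}.

\section{Preliminaries}

Characters are homomorphisms into $\bT=\bR/\bZ$. We write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $0$ in $\bT$, so that $4\|\theta\|\leq|e(\theta)-1|\leq2\pi\|\theta\|$. An induction on $j$ shows that
\begin{equation}\label{nowrap}
\|j\theta\|\leq\gamma<\tfrac14\ \textrm{ for $j=1,\ldots,i$}\quad\Longrightarrow\quad\|\theta\|\leq\gamma/i .
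\end{equation}

We regard $G$ as a dense subgroup of its Bohr compactification $bG$, and identify characters of $G$ with continuous characters of $bG$. Closures of subsets of $G$ are taken in $bG$. Every cofinite subset of $T$ is dense in $bG$. Indeed, $\overline T$ is a closed subsemigroup of a compact group, hence a group, and $bG$ has no isolated points.

\subsection{Transfer times and Bohr sets}

Fix a translation-invariant mean $\lambda$ on $G$ with $\lambda(T)=1$. For $D,D'\subset G$, the set of transfer times
\[
\{g\in G \mid \lambda(D'\cap(D+g))>0\}
\]
is contained in $D'-D$. The next lemma uses the almost periodic part of this correlation. It is a variant of known results on Bohr sets in triple sums, see for instance \cite{BG}.

\begin{lemma}\label{transfer}
Let $D,D'\subset G$, and let $Z\subset G$ be a finite set with $T\asub D+Z$ and $D'-Z=G$. Then there is a non-empty open set $U\subset bG$ such that $U\cap G\subset D'-2D$.
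\end{lemma}

\begin{proof}
Put $c(g)=\lambda(D'\cap(D+g))$. Translations preserve the semi-inner product $\lambda(\varphi_1\overline{\varphi_2})$ on $\ell^\infty(G)$, so $c$ is a matrix coefficient of a unitary representation. Hence $c(g)=\int e(\psi(g))\,d\sigma(\psi)$ for a finite complex measure $\sigma$ on $\widehat G$. Write $c=c_1+c_2$ according to the atomic and continuous parts of $\sigma$. By Wiener's lemma, $|c_2|^2$ has mean zero with respect to every invariant mean. Therefore
\[
\varphi(g):=\lambda\big(d\mapsto 1_D(d)\,c(g+d)\big)=\sum_{\psi}\sigma(\{\psi\})\,\lambda\big(1_D\,e(\psi)\big)\,e(\psi(g)).
\]
The series converges absolutely, so $\varphi$ extends to a continuous non-negative function on $bG$. For every $g\in G$,
\[
\sum_{z\in Z}c(g+z)=\sum_{z\in Z}\lambda\big((D'-z)\cap(D+g)\big)\geq\lambda(D)\geq\frac1{|Z|} .
\]
Thus $\sum_{z\in Z}\varphi(z)\geq\lambda(D)^2>0$, and $U=\{\varphi>0\}$ is non-empty. If $g\in U\cap G$, then $c(g+d)>0$ for some $d\in D$, whence $g+d\in D'-D$.
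\end{proof}

\subsection{A correspondence principle for iterated sumsets}

We need to return from $bG$ to $G$ with only finitely many exceptions. An exceptional set of density zero would not suffice.

\begin{proposition}\label{corr}
Let $D,W\subset G$, and suppose that $T\asub D+Z$ for some finite set $Z$. If $Y\subset bG$ is closed and $Y-3\overline D\subset\overline W$, then
\[
T\cap Y\asub W+3D .
\]
\end{proposition}

\begin{proof}
Suppose that $M=(T\cap Y)\setminus(W+3D)$ is infinite. Let $\mathfrak p$ be a free ultrafilter on $M$, let $\xi\in Y$ be its limit in $bG$, and define
\[
D'=\big\{g\in G \mid \{N\in M \mid N-g\in D\}\in\mathfrak p\big\}.
\]
Then $D'\subset\xi-\overline D$. By the definition of $M$, the set $D'$ is disjoint from $W+2D$.

Given $g\in G$, we have $N-g\in D+Z$ for all but finitely many $N\in M$. So $g+z\in D'$ for some $z\in Z$, and we see that $D'-Z=G$. Let $U$ be the open set from Lemma \ref{transfer}. Then
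\[
\emptyset\neq U\cap G\subset D'-2D\subset\xi-3\overline D\subset\overline W .
\]
Since $U$ is open, it meets $W$. Hence $W$ meets $D'-2D$, which is a contradiction.
\end{proof}

\subsection{Sets of large order in compact groups}

Let $K$ be a compact abelian group with Haar probability measure $m_K$. We shall use the following theorem.

\begin{theorem}[{\cite[Satz 1]{Kn}}]\label{kneser}
Let $Y,E\subset K$ be non-empty compact sets with $m_K(Y+E)<m_K(Y)+m_K(E)$. Then there is an open subgroup $K_o$ such that $Y+E=Y+E+K_o$ and
\[
m_K(Y+E)=m_K(Y+K_o)+m_K(E+K_o)-m_K(K_o).
\]
\end{theorem}

In the rest of this subsection, $L$ and $n$ are positive integers and $E\subset K$ is a compact set such that
\begin{equation}\label{hypE}
0\in E,\qquad nE=K\neq(n-1)E\qand m_K(E)\geq\frac1{Ln}.
\end{equation}
For $\psi\in\widehat K$, put $\rho(\psi)=\max_{x\in E}\|\psi(x)\|$. The function $\rho$ is symmetric and subadditive. It is positive on non-zero characters, because $nE=K$.

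\begin{proposition}\label{structure}
There is an integer $C(L)$, depending only on $L$, with the following property. If \eqref{hypE} holds and $n\geq C(L)$, then there are $\chi\in\widehat K$ and $x_o\in K$ such that $\delta=\rho(\chi)$ satisfies $0<\delta\leq1/6$ and
\[
x_o+\{y\in K \mid \|\chi(y)\|\leq\delta\}\subset C(L)E .
\]
\end{proposition}

Bases of large order in finite cyclic groups were studied in \cite{DHH}. Our proof uses Bogolyubov's method together with a growth condition, a combination which also appears in \cite{Sa}. We begin with two lemmas.

\begin{lemma}\label{growth}
We have $m_K(jE)\geq j/(2Ln)$ for $1\leq j<n$, and $m_K(jE)\leq4j/n$ for all $j\geq1$.
\end{lemma}

\begin{proof}
Let $Y$ be compact and non-empty with $Y+E\neq K$. We claim that
\[
m_K(Y+E)\geq m_K(Y)+\tfrac12m_K(E).
\]
We may assume that Theorem \ref{kneser} applies. The subgroup $K_o$ is then proper, so $E$ meets at least two of its cosets. Thus $m_K(E+K_o)-m_K(K_o)\geq\frac12m_K(E+K_o)$, and the claim follows.

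By induction, $m_K(jE)\geq\frac j2m_K(E)$ whenever $jE\neq K$. This is the lower bound. For $j<n$, we apply the same argument to the set $jE$ and the integer $i=\lfloor(n-1)/j\rfloor\geq n/(2j)$. It gives $1\geq\frac i2m_K(jE)$, which is the upper bound. For $j\geq n$ the upper bound is trivial.
\end{proof}

Put $\eps=1/(200L)$.

\begin{lemma}\label{bogol}
For every $0<\gamma<1/4$ there is an integer $R=R(L,\gamma)$ such that, whenever $i\geq1$ and $2Ri<n$, the set $6RiE$ contains a translate of
\[
V(\gamma/i):=\big\{y\in K \mid \|\psi(y)\|\leq\eps\ \textrm{ for all $\psi$ with $\rho(\psi)\leq\gamma/i$}\big\}.
\]
\end{lemma}

\begin{proof}
Let $\eta=2\eps\gamma$, and choose $R$ with $(1+\eta)^R>16L$. By Lemma \ref{growth}, we have $m_K(2RiE)\leq16L\,m_K(RiE)$. Hence there is $j$ with $Ri\leq j<2Ri$ such that $Y=jE$ satisfies
\[
m_K(Y+iE)\leq(1+\eta)\,m_K(Y).
\]
Let $\nu=1_Y/m_K(Y)$. For $x\in iE$, both $Y$ and $Y+x$ lie in $Y+iE$. Their symmetric difference thus has measure at most $2\eta\,m_K(Y)$, and so
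\[
|\widehat\nu(\psi)|\,|e(\psi(x))-1|\leq2\eta,\quad\textrm{for all $\psi\in\widehat K$}.
\]
If $|\widehat\nu(\psi)|\geq\eps$, it follows that $\|\psi(x)\|\leq\gamma$ on $iE$, whence $\rho(\psi)\leq\gamma/i$ by \eqref{nowrap}.

The function $\Phi=\nu*\nu*\nu$ is continuous, has integral $1$, and vanishes outside $3Y$. By Lemma \ref{growth}, $m_K(3Y)\leq24L\,m_K(Y)$. So there is a point $x_o$ with $\Phi(x_o)\geq1/(24L\,m_K(Y))$.

Let $y\in V(\gamma/i)$. For each $\psi$, either $|\widehat\nu(\psi)|<\eps$ or $\|\psi(y)\|\leq\eps$. By Parseval's identity,
\[
|\Phi(x_o+y)-\Phi(x_o)|\leq\sum_\psi|\widehat\nu(\psi)|^3\,|e(\psi(y))-1|\leq\frac{2\pi\eps}{m_K(Y)}<\Phi(x_o).
\]
Therefore $x_o+y\in3Y\subset6RiE$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
Define
\[
R_0=R(L,\tfrac15),\quad M=144LR_0,\quad \gamma=\min\Big(\eps,\frac1{12M}\Big),\quad R_1=R(L,\gamma),
\]
and $C(L)=\max(18R_0,6R_1)$.

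We first use Lemma \ref{bogol} at the largest scale. Let $i=\lfloor(n-1)/(6R_0)\rfloor\geq n/(12R_0)$. Since $6R_0iE\neq K$, we have $V(1/(5i))\neq K$. So there is a non-zero character on which $\rho$ is at most $3R_0/n\leq1/6$.

If $\rho(\psi)\leq1/6$, then $|\widehat{1_E}(\psi)|\geq m_K(E)/2$. Parseval's identity gives
\begin{equation}\label{count}
|\{\psi \mid \rho(\psi)\leq1/6\}|\leq\frac4{m_K(E)}\leq4Ln .
\end{equation}
In particular, there is a non-zero character $\chi$ for which $\delta=\rho(\chi)$ is minimal, and $0<\delta\leq3R_0/n$.

We claim that every $\psi$ with $\rho(\psi)\leq\gamma$ equals $s\chi$ for an integer $s$ with $|s|\delta=\rho(\psi)$. There are more than $4Ln$ pairs of integers $(a,b)$ with $0\leq a\leq1/(12\delta)$ and $0\leq b\leq M$, and each of them satisfies $\rho(a\chi+b\psi)\leq1/6$. By \eqref{count}, two of these characters coincide. Hence
\[
a\chi=b\psi,\quad\textrm{for some $(a,b)\neq(0,0)$ with $|a|\leq1/(12\delta)$ and $|b|\leq M$}.
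\]
Let $\tilde\chi,\tilde\psi:E\to[-1/6,1/6]$ be the real lifts of $\chi$ and $\psi$. The function $a\tilde\chi-b\tilde\psi$ is integer-valued and bounded by $1/6$, so it vanishes. As $\tilde\chi\not\equiv0$, we have $b\neq0$, and $\tilde\psi=\theta\tilde\chi$ with $\theta=a/b$. If $s$ is an integer nearest to $\theta$, then
\[
\rho(\psi-s\chi)=|\theta-s|\,\delta<\delta .
\]
By minimality, $\psi=s\chi$, and then $\theta=s$. This proves the claim.

Since $\gamma\leq\eps$, the claim shows that every $y$ with $\|\chi(y)\|\leq\delta$ lies in $V(\gamma)$. It remains to apply Lemma \ref{bogol} with $i=1$.
\end{proof}

\subsection{Full intervals}

Let $B\subset G$, and let $\chi$ be a character of $G$.

\begin{definition}
A set $J\subset\bR$ is \emph{$j$-full} if $T\cap\chi^{-1}(J\bmod1)\asub jB$.

An interval $[\alpha,\beta]\subset\bR$ with $0<\beta-\alpha<1/2$ \emph{$\chi$-controls $B$} if its image in $\bT$ is the shortest closed arc which contains $\chi(B)$. We call $w=\beta-\alpha$ the \emph{width}.
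\end{definition}

Subsets and finite unions of $j$-full sets are $j$-full. If an interval of length at least $1$ is closed and $j$-full, then $\ord(B)\leq j$. Since $T\asub T+b$ for every $b\in B$, we also have
\begin{equation}\label{shift}
J\textrm{ is $j$-full and }(\theta\bmod1)\in\chi(B)\quad\Longrightarrow\quad J+\theta\textrm{ is $(j+1)$-full}.
\end{equation}

\begin{lemma}\label{spread}
Suppose that $[\alpha,\beta]$ $\chi$-controls $B$ with width $w$, and that $[s,t]$ is $j$-full, where $t-s\geq w$. Then for every $i\geq0$, all compact subintervals of $(s+i\alpha,t+i\beta)$ are $(j+i)$-full.
\end{lemma}

\begin{proof}
Let $\alpha'<\beta'$ be points of $[\alpha,\beta]$ which project into $\chi(B)$. The interval $[s+i\alpha',t+i\beta']$ has length at least $\beta'-\alpha'$. So the union of its translates by $\alpha'$ and $\beta'$ is the corresponding interval for $i+1$. By \eqref{shift} and induction, $[s+i\alpha',t+i\beta']$ is $(j+i)$-full. Finally, $\alpha'$ and $\beta'$ can be chosen arbitrarily close to $\alpha$ and $\beta$.
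\end{proof}

\subsection{Combining the ingredients}

\begin{proposition}[Reduction to the circle]\label{mainprop}
For all $k\geq1$ and $c>0$ there is a constant $C=C(k,c)$ with the following property. Let $h\geq C$, $B\subset G$ and $f_1,\ldots,f_k\in G$, and suppose that
\[
\ord(B\cup\{f_1,\ldots,f_k\})\leq h\qand ch^{k+1}\leq\ord(B)<\infty .
\]
Then there are a character $\chi$ of $G$ and an interval which $\chi$-controls $B$, whose width $w$ satisfies
\[
\ord(B)\leq\frac1w+Ch .
\]
\end{proposition}

\begin{proof}
The statement is unchanged if $B$ and the $f_i$ are translated by the same element, so we assume that $0\in B$. Put
\[
D=hB,\qquad E=\overline D\qand Z=\{x_1f_1+\cdots+x_kf_k \mid x_i\in\{0,\ldots,h\}\}.
\]
Then $T\asub D+Z$. Hence $E+Z=bG$, and $m_{bG}(E)\geq(2h)^{-k}$.

Since $B$ has finite order, there is a least $n$ with $nE=bG$. Proposition \ref{corr}, with $Y=bG$ and $W=nD$, shows that $\ord(B)\leq(n+3)h$. Thus $n\geq ch^k/2$ for large $h$, and \eqref{hypE} holds with $L=\lceil2^{k+1}/c\rceil$. For large $h$ we also have $n\geq C(L)$. Let $\chi$, $\delta$ and $x_o$ be given by Proposition \ref{structure}.

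If $b\in B$, then $b,2b,\ldots,hb\in E$, so $\|\chi(b)\|\leq\delta/h$ by \eqref{nowrap}. Moreover, $\chi$ is not constant on $B$, since $0\in B$ and $\delta>0$. Hence $B$ is $\chi$-controlled by an interval of width $0<w\leq2\delta/h$.

The set $V=\{y\in bG \mid \|\chi(y)\|\leq\delta\}$ contains $-E$. Therefore $Y=4x_o+V$ satisfies
\[
Y-3E\subset4(x_o+V)\subset4C(L)E=\overline{4C(L)D}.
\]
A second application of Proposition \ref{corr} gives $T\cap Y\asub jB$, where $j=(4C(L)+3)h$. In other words, some closed interval of length $2\delta\geq w$ is $j$-full. We apply Lemma \ref{spread} with $i=\lfloor1/w\rfloor$. The resulting open interval has length at least $(i+1)w>1$, and so $\ord(B)\leq j+1/w$.
\end{proof}

\subsection{Lattice coverings by triangles}

The next lemma is a form of the classical description of planar lattices by L-shaped tiles, see \cite{Fa,WC}. The choice of minimal vectors in the proof is familiar from \cite{He}.

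\begin{lemma}\label{lattice}
Let $\Lambda\subset\bR^2$ be a lattice with $\Lambda+H\Delta_2=\bR^2$. Then $\Lambda$ has a basis $u=(s,-b)$, $v=(-a,t)$ with $0\leq a,b\leq\min(s,t)$, such that
\[
H_o:=s+t-\mu\leq H,\quad\textrm{where $\mu=\min(a,b)$}.
\]
Furthermore,
\begin{equation}\label{deficit}
\covol(\Lambda)=\frac{H_o^2}3-\frac{(3\mu-H_o)^2}{12}-\frac{(s-t)^2}4-\mu|a-b| .
\end{equation}
\end{lemma}

\begin{proof}
We use the three linear forms $x$, $y$ and $z=-x-y$. Assume first that none of them vanishes at a non-zero point of $\Lambda$. Choose
\begin{itemize}
\item $u\in\Lambda\cap\{y<0,\ z<0\}$ with $x(u)$ minimal,
\item $v\in\Lambda\cap\{x<0,\ z<0\}$ with $y(v)$ minimal,
\item $v'\in\Lambda\cap\{x<0,\ y<0\}$ with $z(v')$ minimal.
\end{itemize}
We have $z(u+v)<0$ and $y(u+v)<y(v)$, so the choice of $v$ forces $x(u+v)>0$. In the same way, $y(u+v)>0$. Comparing $v'$ with $-(u+v)$, we get $z(u+v+v')\leq0$. By symmetry, all three forms are non-positive at $u+v+v'$, whence $u+v+v'=0$. Writing $u=(s,-b)$ and $v=(-a,t)$, the signs found so far say that $0<a,b<\min(s,t)$.

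Suppose that the triangle with vertices $0$, $u$, $u+v$ contains a further lattice point $p$. Then $0<x(p)<x(u)$ and $-z(v')<z(p)<0$. If $y(p)<0$, then $p$ contradicts the choice of $u$. If $y(p)>0$, then $-p$ contradicts the choice of $v'$. So there is no such point, and $u,v$ is a basis.

Every lattice point $iu+jv$ satisfies one of the following inequalities:
\[
x\geq s\ \ (\textrm{if $i\geq1$, $j<i$}),\qquad y\geq t-b\ \ (\textrm{if $j\geq1$, $i\leq j$}),\qquad x+y\leq0\ \ (\textrm{if $i,j\leq0$}).
\]
For $\eta>0$, choose $p\in\Lambda$ with $(s-\eta,t-b-\eta)\in p+H\Delta_2$. The first two inequalities fail at $p$, so the third one holds, and $s+t-b-2\eta\leq H$. Thus $s+t-b\leq H$, and symmetrically $s+t-a\leq H$.

For a general lattice, we apply this to rotations of $\Lambda$ by generic angles tending to zero. These cover the plane with $H+o(1)$ in place of $H$. The resulting bases are bounded, because $s,t\leq H_o$. A subsequence of them converges to a basis of $\Lambda$ with the required properties.

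Finally, $\covol(\Lambda)=st-ab$. Substituting $4st=(H_o+\mu)^2-(s-t)^2$ and $ab=\mu^2+\mu|a-b|$ gives \eqref{deficit}.
\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

In this section all implied constants are absolute, and $h$ is larger than a suitable absolute constant. We translate so that the removed element is $0$. It is then enough to consider a set $B\subset G$ with
\begin{equation}\label{assume}
T\asub\bigcup_{j=0}^hjB\qand q_h-1\leq\ord(B)<\infty .
\end{equation}
We shall prove that $\ord(B)=q_h-1$, and that $B$ maps onto two consecutive classes in a cyclic quotient of order $q_h$. Together with Example \ref{ex1}, this gives both theorems.

By Proposition \ref{mainprop}, there are a character $\chi$ and an interval $[\alpha,\beta]$ which $\chi$-controls $B$, whose width satisfies
\begin{equation}\label{first}
\frac1w\geq\frac{h^2}3-O(h).
\end{equation}
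Let $Q$ be the closure of $\chi(G)$ in $\bT$. If $Q$ is finite of order $q$, then $\alpha$ and $\beta$ lie in $\frac1q\bZ$ and project into $\chi(B)$. In this case $r=qw$ is a positive integer. If $Q=\bT$, we put $r=\infty$.

\medskip
\noindent\emph{Step 1: the covering.} Define
\[
\Pi=\{(x,y)\in\bR^2 \mid x+y\in\bZ\},\qquad \ell(x,y)=\alpha x+\beta y=\alpha(x+y)+wy,
\]
and $\Lambda=\{p\in\Pi \mid \ell(p)\in\bZ\}$. This is a lattice of covolume $1/w$. For $0\leq j\leq h$,
\begin{equation}\label{rows}
g\in jB\quad\Longrightarrow\quad\chi(g)=\ell(x,y)\bmod1\ \textrm{ for some $(x,y)\in h\Delta_2$ with $x+y=j$}.
\end{equation}
By \eqref{assume} and compactness, the image of $\ell(\Pi\cap h\Delta_2)$ in $\bT$ contains $Q$. So $\Lambda+h\Delta_2$ contains every $p\in\Pi$ with $(\ell(p)\bmod1)\in Q$. For finite $r$, these are the points of $\Pi$ with $y\in\frac1r\bZ$. For $r=\infty$, they are all points of $\Pi$.

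Any point of the plane can be moved to such a point by decreasing $y$ by at most $1/r$, and then decreasing $x$ by at most $1$. Hence $\Lambda+(h+1+1/r)\Delta_2=\bR^2$. We take $u=(s,-b)$, $v=(-a,t)$, $\mu$ and $H_o$ from Lemma \ref{lattice}, so that
\begin{equation}\label{Hbound}
H_o\leq h+1+\frac1r\leq h+2 .
\end{equation}
By \eqref{first}, we have $H_o=h+O(1)$, and each of the three subtracted terms in \eqref{deficit} is $O(h)$. It follows that
\begin{equation}\label{shape}
u=\tfrac h3(2,-1)+O(\sqrt h),\qquad v=\tfrac h3(-1,2)+O(\sqrt h)\qand a-b=O(1).
\end{equation}

\medskip
\noindent\emph{Step 2: points which are covered once.} Call $p\in\Pi$ \emph{private} if $p+p'\notin h\Delta_2$ for all $p'\in\Lambda\setminus\{0\}$. We note that
\begin{equation}\label{private}
\textrm{if $P$ is a set of private points on the line $x+y=j$, then $\ell(P)$ is $j$-full.}
\end{equation}
Indeed, all but finitely many $g\in T$ belong to $iB$ for some $0\leq i\leq h$. If also $\chi(g)=\ell(p)\bmod1$ with $p\in P$, then \eqref{rows} gives a point of $(p+\Lambda)\cap h\Delta_2$ with coordinate sum $i$. That point must be $p$, so $i=j$.

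Put
\[
\zeta=h-(s+t-a-b)=h-H_o+\max(a,b),
\]
and note that $\zeta=a+O(1)$. We claim that a point $p=(x,y)\in\Pi$ is private if
\begin{equation}\label{criterion}
|p-(a,0)|\leq\sqrt h,\qquad x<a\qand x+y>\zeta .
\end{equation}
Suppose that $p+iu+i'v\in h\Delta_2$ with $i,i'\in\bZ$. By \eqref{shape}, we have $i,i'=O(1)$, and the integer point
\[
(1,0)+i(2,-1)+i'(-1,2)
\]
is within $O(h^{-1/2})$ of $3\Delta_2$. So it belongs to $3\Delta_2$. The difference of its coordinates is $1$ modulo $3$, which leaves only the points $(1,0)$, $(0,2)$ and $(2,1)$. They correspond to $iu+i'v=0$, $v$ and $u+v$. But $p+v$ has a negative first coordinate, and $p+u+v$ has coordinate sum larger than $h$. This proves the claim.

By symmetry, $p$ is also private if $|p-(0,b)|\leq\sqrt h$, $y<b$ and $x+y>\zeta$.

\medskip
\noindent\emph{Step 3: a bounded error.} Let $j=\lfloor\max(a,b,\zeta)\rfloor+1$, and put
\[
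y_o=j-a+1\qand x_o=j-b+1 .
\]
These two numbers are positive and $O(1)$. By Step 2, the points of the line $x+y=j$ with $a-2\leq x\leq a-1$ are private, and so are those with $b-2\leq y\leq b-1$. By \eqref{private}, the intervals
\[
j\alpha+w\,[y_o,y_o+1]\qand j\beta-w\,[x_o,x_o+1]
\]
are $j$-full. Let $N\geq2j$. Lemma \ref{spread} shows that all compact subintervals of
\[
N\alpha+w\,(y_o,\ N-j+y_o+1)\qand N\alpha+w\,(j-x_o-1,\ N-x_o)
\]
are $N$-full. These two intervals overlap, so every compact subinterval of $N\alpha+w\,(y_o,N-x_o)$ is $N$-full. We take $N=\lfloor1/w+x_o+y_o\rfloor+1$, which exceeds $2j$ by \eqref{first}. The last interval then has length greater than $1$, whence
\begin{equation}\label{second}
\ord(B)\leq\frac1w+O(1).
\end{equation}

\medskip
\noindent\emph{Step 4: the exact order.} By \eqref{assume} and \eqref{second},
\[
\covol(\Lambda)=\frac1w\geq\frac{(h+2)^2}3-O(1).
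\]
We insert this in \eqref{deficit}. Since $H_o\leq h+2$ and $\mu=h/3+O(\sqrt h)$, we obtain
\[
H_o\geq h+2-O(1/h)\qand|a-b|=O(1/h).
\]
Now \eqref{Hbound} forces $r=1$. Thus $Q$ is finite of order $q=1/w$, and $\chi(B)$ consists of the images of $\alpha$ and $\alpha+1/q$. Moreover, $\Lambda\subset\bZ^2$. So $a$, $b$ and $H_o$ are integers, and therefore
\[
H_o=h+2,\qquad a=b\qand\zeta=a-2 .
\]

By Step 2, the points $(a-1,0)$ and $(0,a-1)$ are private. It follows from \eqref{private} and \eqref{shift} that $\{\ell(x,y)\}$ is $(x+y)$-full for all $(x,y)\in\bN_0^2$ with $\max(x,y)\geq a-1$. As $q-1\geq2a$, this applies to all $q$ points of $\bN_0^2$ with $x+y=q-1$. Their $\ell$-values are $(q-1)\alpha+y/q$ for $0\leq y<q$, and these exhaust $Q$. Hence
\[
\ord(B)\leq q-1 .
\]

By \eqref{deficit}, we have $3q\leq(h+2)^2$. Equality would force $s=t=2a$, so that $\Lambda\subset a\bZ^2$ with $a>1$. This is impossible, because $\ell$ embeds $\bZ^2/\Lambda$ into the cyclic group $Q$. Thus $3q\leq(h+2)^2-1$, which means that $q\leq q_h$. Comparing with \eqref{assume}, we conclude that
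\[
q=q_h\qand\ord(B)=q_h-1 .
\]
After identifying $Q$ with $\bZ/q_h\bZ$, the character $\chi$ becomes the homomorphism $\pi$ in Theorem \ref{thm2}. This completes the proof of both theorems. \qed

\section{Proof of Theorem \ref{thm3}}

We write $d=k+1$, and $|x|=x_1+\cdots+x_k$ for $x\in\bN_0^k$.

\subsection{The upper bound}

Suppose that $A=B\cup\{f_1,\ldots,f_k\}$ has order at most $h$, and that $B$ has finite order. In proving \eqref{upperk}, we may assume that $\ord(B)\geq\kappa_kh^d$. For large $h$, Proposition \ref{mainprop} provides a character $\chi$ and an interval $[\alpha,\alpha+w]$ which $\chi$-controls $B$, with
\begin{equation}\label{third}
\ord(B)\leq\frac1w+C(k,\kappa_k)\,h .
\end{equation}
Choose real numbers $\theta_i$ with $\chi(f_i)=\alpha+\theta_i\bmod1$, and define
\[
\ell(y,x)=wy+\sum_{i=1}^k\theta_ix_i\qand\Lambda=\{(y,x)\in\bR\times\bZ^k \mid \ell(y,x)\in\bZ\}.
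\]
Then $\Lambda$ is a lattice in $\bR^d$ of covolume $1/w$.

Every element of $\chi(hA)$ has the form $h\alpha+\ell(y,x)\bmod1$, with $x\in\bN_0^k$, $y\geq0$ and $y+|x|\leq h$. The set of these values is compact, so it contains the closure $Q$ of $\chi(G)$. Since $(w\bmod1)\in Q$, we have $Q+[0,w]=\bT$. Hence every real number is congruent modulo $1$ to some $\ell(y,x)$ with $x\in\bN_0^k$, $y\geq0$ and $y+|x|\leq h+1$. In other words,
\[
\bR\times\bZ^k\subset\Lambda+(h+1)\Delta_d .
\]
Rounding down the last $k$ coordinates of a point of $\bR^d$, we see that $\Lambda+(h+k+1)\Delta_d=\bR^d$. By \eqref{defkappa}, this gives $1/w\leq\kappa_k(h+k+1)^d$. Now \eqref{upperk} follows from \eqref{third}.

If $G$ has finite exponent $N$, then every width is at least $1/N$. So for any fixed $c>0$ and large $h$, the inequality $\ord(B)\geq ch^d$ would imply $\ord(B)\leq N+C(k,c)h$, which is absurd. Thus $X_T(h,k)=o(h^d)$ in this case.

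\subsection{The lower bound}

Suppose that $G$ has unbounded exponent. Then $G$ has a character $\chi$ of infinite order. Otherwise, by Baire's theorem, one of the closed subgroups $\{\psi \mid N\psi=0\}$ would be open in the compact group $\widehat G$, and both $\widehat G$ and $G$ would have bounded exponent. Note that $\chi$ maps every cofinite subset of $T$ onto a dense subset of $\bT$.

Fix $0<\eta<\kappa_k$, and choose a lattice $\Lambda_o$ with $\Lambda_o+\Delta_d=\bR^d$ and $\covol(\Lambda_o)>\kappa_k-\eta$. A linear map close to the identity sends $\Delta_d$ into a translate of $(1+\eta)\Delta_d$. So $\Lambda_o$ has an open neighbourhood $\mathcal U$ in the space of lattices such that
\[
\Lambda+(1+\eta)\Delta_d=\bR^d\qand\covol(\Lambda)>\kappa_k-\eta,\quad\textrm{for all $\Lambda\in\mathcal U$}.
\]

We next pass to a lattice with cyclic quotient, by a perturbation of the kind used in \cite{PS}. Let $\be_0,\ldots,\be_k$ be the standard basis of $\bR^d$, and pick a lattice in $\mathcal U$ which is contained in $\bQ^d$. It has a basis $v_0,\ldots,v_k$ with $v_j\in\bQ\be_0+\cdots+\bQ\be_j$. Let $N$ be a common denominator of all the coordinates. Given a large $h$, let $s$ be the largest multiple of $N$ with $(1+\eta)s\leq h-3$, and let $\Lambda\subset\bZ^d$ be spanned by
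\[
sv_0+\be_1,\quad sv_1+\be_2,\quad\ldots,\quad sv_{k-1}+\be_k,\quad sv_k .
\]
For large $h$, we have $s^{-1}\Lambda\in\mathcal U$. Modulo $\Lambda$, each $\be_{j+1}$ is an integer combination of $\be_0,\ldots,\be_j$. Hence $\bZ^d/\Lambda$ is cyclic, generated by $\be_0$, and its order satisfies
\begin{equation}\label{qlarge}
q>(\kappa_k-\eta)s^d .
\end{equation}
Choose integers $g_i$ with $\be_i\equiv g_i\be_0$ modulo $\Lambda$. Since $\Lambda+(h-3)\Delta_d=\bR^d$, every residue modulo $q$ has the form
\begin{equation}\label{residues}
y+\sum_{i=1}^kx_ig_i,\quad\textrm{with $(y,x)\in\bN_0\times\bN_0^k$ and $y+|x|\leq h-3$}.
\end{equation}

Now consider the Sturmian set
\[
B=T\cap\chi^{-1}\big((0,1/q)\bmod1\big).
\]
The interval $(0,1/q)$ is $1$-full, and $\chi(B)$ is dense in its image. By \eqref{shift}, the interval $(0,j/q)$ is a union of open $j$-full intervals, so all of its compact subsets are $j$-full. In particular, $\ord(B)\leq q+1$. On the other hand, $\chi(jB)$ is not dense in $\bT$ when $j<q$, so $\ord(B)\geq q$.

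Choose $f_i\in T$ with $\|\chi(f_i)-g_i/q\|\leq1/(2hq)$, and let $A=B\cup\{f_1,\ldots,f_k\}$. Fix $(y,x)$ as in \eqref{residues}, and suppose that $g\in T$ satisfies
\begin{equation}\label{arcs}
\chi(g)\in\frac1q\Big(y+\sum_ix_ig_i+[1,2]\Big)\bmod1 .
\end{equation}
Then $\chi(g-\sum_ix_if_i)$ lies in the image of $\frac1q[y+\frac12,y+\frac52]$. This is a compact subset of $(0,(h-|x|)/q)$. Hence all but finitely many such $g$ belong to
\[
\sum_ix_if_i+(h-|x|)B\subset hA .
\]
By \eqref{residues}, the finitely many arcs in \eqref{arcs} cover $\bT$. Thus $\ord(A)\leq h$, and so $X_T(h,k)\geq q$. By \eqref{qlarge},
\[
\varliminf_{h\to\infty}\frac{X_T(h,k)}{h^d}\geq\frac{\kappa_k-\eta}{(1+\eta)^d}.
\]
Letting $\eta$ tend to zero completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BGL} P.-Y. Bienvenu, B. Girard and T. H. L\^e, \emph{On additive bases in infinite abelian semigroups}, arXiv:2002.03919.

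\bibitem{BF} M. Bj\"orklund and A. Fish, \emph{Approximate invariance for ergodic actions of amenable groups}, arXiv:1607.02575.

\bibitem{BFS} M. Bj\"orklund, A. Fish and I. D. Shkredov, \emph{Sets of transfer times with small densities}, arXiv:1912.08999.

\bibitem{BG} M. Bj\"orklund and J. T. Griesmer, \emph{Bohr sets in triple products of large sets in amenable groups}, J. Fourier Anal. Appl. 25 (2019).

\bibitem{Bloom} T. F. Bloom, \emph{Erd\H{o}s Problem \#336}, \url{https://www.erdosproblems.com/336}.

\bibitem{DF} R. Dougherty and V. Faber, \emph{The degree-diameter problem for several varieties of Cayley graphs I: the abelian case}, SIAM J. Discrete Math. 17 (2004), 478--519.

\bibitem{DHH} P. Dukes, P. Hegarty and S. Herke, \emph{On the possible orders of a basis for a finite cyclic group}, Electron. J. Combin. 17 (2010).

\bibitem{EG} P. Erd\H{o}s and R. L. Graham, \emph{On bases with an exact order}, Acta Arith. 37 (1980), 201--207.

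\bibitem{Fa} I. F\'ary, \emph{Sur la densit\'e des r\'eseaux de domaines convexes}, Bull. Soc. Math. France 78 (1950), 152--161.

\bibitem{Gr} G. Grekos, \emph{Sur l'ordre d'une base additive}, S\'eminaire de Th\'eorie des Nombres de Bordeaux, 1987--1988.

\bibitem{He} J. Herzog, \emph{Generators and relations of abelian semigroups and semigroup rings}, Manuscripta Math. 3 (1970), 175--193.

\bibitem{Jia} X.-D. Jia, \emph{Exact order of subsets of asymptotic bases in additive number theory}, J. Number Theory 28 (1988), 205--218.

\bibitem{Kn} M. Kneser, \emph{Summenmengen in lokalkompakten abelschen Gruppen}, Math. Z. 66 (1956), 88--110.

\bibitem{LLP} V. Lambert, T. H. L\^e and A. Plagne, \emph{Additive bases in groups}, Israel J. Math. 217 (2017), 383--411.

\bibitem{Na} J. C. M. Nash, \emph{Some applications of a theorem of M. Kneser}, J. Number Theory 44 (1993), 1--8.

\bibitem{NN} J. C. M. Nash and M. B. Nathanson, \emph{Cofinite subsets of asymptotic bases for the positive integers}, J. Number Theory 20 (1985), 363--372.

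\bibitem{PS} A. Paz and C. P. Schnorr, \emph{Approximating integer lattices by lattices with cyclic factor groups}, Proceedings of ICALP 1987, Lecture Notes in Comput. Sci. 267.

\bibitem{Pl} A. Plagne, \emph{\`A propos de la fonction $X$ d'Erd\H{o}s et Graham}, Ann. Inst. Fourier 54 (2004), 1717--1767.

\bibitem{Sa} T. Sanders, \emph{A Fre\u{\i}man-type theorem for locally compact abelian groups}, Ann. Inst. Fourier 59 (2009).

\bibitem{WC} C. K. Wong and D. Coppersmith, \emph{A combinatorial problem related to multimodule memory organizations}, J. ACM 21 (1974), 392--402.

\end{thebibliography}

\end{document}
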